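\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\TC}{T_{\C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Closed $n$-manifolds in $\C^n$]{Stein neighbourhoods, rational convexity and hyperbolic tangencies of closed $n$-manifolds in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$. Every closed real $n$-dimensional submanifold of a complex $n$-manifold admits a $C^0$-small smooth isotopy to one that is locally polynomially convex and has a basis of Stein tubular neighbourhoods. In $\C^n$, a further isotopy makes it rationally convex. Consequently every closed $n$-manifold has a smooth polynomially convex embedding in $\C^{n+1}$, which is optimal. We also determine when all complex tangencies can be made hyperbolic and, for even $n$, which loci then occur.
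\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, not necessarily orientable, and $X$ is a complex manifold of complex dimension $n$. Embeddings and isotopies are $C^\infty$, and $\TC M=TM\otimes\C$. Near a point where its complex tangent space is a line, $M\subset X$ has equations
\[
\Im\zeta=O(|x|^2+|z|^2),\qquad w=az^2+bz\bar z+c\bar z^2+O(|x|^2+|x||z|+|z|^3)
\]
in holomorphic coordinates $(\zeta,z,w)\in\C^{n-2}\times\C\times\C$, with $x=\Re\zeta$. The point is \emph{hyperbolic} if $|b|<2|c|$ and \emph{elliptic} if $|b|>2|c|$. We call an embedding \emph{hyperbolic} if all its CR-singular points are hyperbolic.

\subsection*{Previous results}
Answering a question of Webster \cite{We}, Slapar and Strle \cite{SS} constructed a hyperbolic embedding $S^4\hookrightarrow\C^4$ whose CR-singular locus is a surface of genus two. Its image is locally polynomially convex and has a basis of strongly pseudoconvex Stein tubular neighbourhoods. For such neighbourhoods of real surfaces, see \cite{Fo,Sl}.

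A closed totally real $n$-manifold in $\C^n$ is rationally convex if and only if it is Lagrangian for a K\"ahler form \cite{DS}. By Gromov's theorem on exact Lagrangians, this is impossible when $H^1(M;\R)=0$. Cieliebak and Eliashberg \cite{CE} determined the topology of rationally convex \emph{domains} for $n\ge3$. In $\C^2$, singular Lagrangian surfaces were used to obtain rationally convex sets in \cite{NS,ShS}, and smooth rationally convex surfaces with hyperbolic points were constructed in \cite{DL}.

Izzo and Stout \cite{IS} asked for the least $N$ such that every closed $n$-manifold has a smooth polynomially convex embedding in $\C^N$. The best results known to us are $N=n+1$ for $n\le11$, by Arosio, Samuelsson Kalm and Wold \cite{ASW}, and $N\le\lfloor5n/4\rfloor$ for $n\ge4$, by Gupta and Shafikov \cite{GS}.

\subsection*{New results}
The convexity properties found in \cite{SS} hold in every isotopy class, for every $M$ and $X$.

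\begin{main}\label{A}
Every embedding $f_0:M\to X$ admits an arbitrarily $C^0$-small isotopy to an embedding $f$ such that:
\begin{enumerate}
\item $f(M)$ has a basis of smoothly bounded, strongly pseudoconvex Stein tubular neighbourhoods;
\item $f(M)$ is locally polynomially convex and has no elliptic points;
\item functions holomorphic near $f(M)$ are uniformly dense in $C(f(M))$.
\end{enumerate}
\end{main}

In $\C^n$ we obtain global convexity. Here the isotopy is not claimed to be small.

\begin{main}\label{B}
Every embedding $M\to\C^n$ is isotopic to an embedding $f$ that satisfies \textup{(1)--(3)} and has rationally convex image. There is a polynomial $q$ without zeros on $f(M)$ such that $\C[Z_1,\dots,Z_n,1/q]$ is dense in $C(f(M))$.
\end{main}

\begin{corollary}\label{poly}
$M$ has a smooth polynomially convex embedding in $\C^{n+1}$ on which every continuous function is a uniform limit of polynomials.
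\end{corollary}

This settles the question of Izzo and Stout. Both target dimensions are optimal for every $M$. Indeed, a closed $n$-manifold in $\C^n$ is never polynomially convex \cite{St}. A rationally convex compact set in $\C^{n-1}$ has a Stein neighbourhood basis, so its \v Cech cohomology with $\Z/2$ coefficients vanishes in degree $n$. Theorems \ref{A} and \ref{B} fail for $S^2\subset\C^2$ \cite{Ne1}.

Let $e(f_0)\in\Z$ be the (twisted) normal Euler number, where $X$ is oriented by the frames $(v_1,\dots,v_n,iv_1,\dots,iv_n)$.

\begin{main}\label{C}
Let $f_0:M\to X$ be an embedding. Put $\alpha=[f_0^*TX]-[\TC M]\in\widetilde K(M)$ and $L=\det\alpha$.
\begin{enumerate}
\item[(a)] $f_0$ is isotopic to a hyperbolic embedding if and only if $\alpha=L^2-L$.
\item[(b)] Suppose that this holds and that $n$ is even. A closed submanifold $\Sigma\subset M$ of codimension two is the CR-singular locus of such an embedding if and only if $\Sigma$, with some coorientation, is dual to $c_1(L)$, and $\chi(\Sigma)=e(f_0)-\chi(M)$.
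\item[(c)] These embeddings can be chosen to satisfy \textup{(1)--(3)}. If $X=\C^n$, they can also be chosen rationally convex, provided in \textup{(b)} that $\Sigma\ne\varnothing$.
\end{enumerate}
\end{main}

For orientable $M\subset\C^n$, condition (a) says that $\TC M$ is trivial, and $e(f_0)=0$. Thus \emph{every sphere $S^n$, $n\ge3$, has a rationally convex hyperbolic embedding in $\C^n$}. For $S^4\subset\C^4$, the possible loci are exactly the closed orientable surfaces in $S^4$ with $\chi=-2$, which may be knotted or disconnected.

\subsection*{Method}
We allow the nongeneric singularities $\R^{n-2k}\times\prod_j\{w_j=\bar z_j^{m_j}\}$. They have good convexity properties, and a theorem of Segal implies that they can carry every class in $\widetilde K(M)$.

From \cite{SS} we take the plan of fixing a model near the singular locus and then applying Gromov's $h$-principle, the multiplier in Lemma~\ref{rho}, and the function $h$ in Lemma~\ref{top}. The stratumwise use of \cite{AW} follows \cite{GS}. Lagrangian caps were used for rational convexity in \cite{CE}. The relation between hyperbolic points and Lagrangian cones in $\C^2$ is used in \cite{DL}; see also \cite{NS}.

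\subsection*{Quoted theorems}
Besides standard differential topology and complex analysis, we use the following.

\begin{itemize}
\item[(G)] \cite[\S2.4.5]{Gr}, \cite[Ch.~19]{EMi}. Totally real immersions satisfy the relative $C^0$-dense $h$-principle. Further, let $f$ embed a compact $n$-manifold with boundary in $X$. If $df$ is homotopic to a totally real monomorphism through real monomorphisms fixed near the boundary, then $f$ has a $C^0$-small isotopy, fixed near the boundary, to a totally real embedding.

\item[(AW)] \cite[Theorem 1.4]{AW}. Let $K\subset\C^n$ be compact and polynomially convex. Let $g:P\to\C^n$ be a totally real embedding of a compact manifold, possibly with boundary, of dimension $<n$. There is an arbitrarily $C^1$-close smooth embedding $g'$, equal to $g$ on $g^{-1}(K)$, with $K\cup g'(P)$ polynomially convex.

\item[(S)] \cite{Se}. Every class in $\widetilde K(M)$ is $u^*(\mathcal O(1)-1)$ for a stable map $u:M_+\to\CP^\infty$.

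\item[(EM)] \cite[Theorem 2.2]{EM}. Let $Y^{2n}$, $n\ge3$, be a Liouville manifold with a negative end. Let $\Gamma^n\subset Y$ be a connected, properly embedded submanifold which in that end is the cylinder over a Legendrian $\Lambda$. Assume that some component of $\Lambda$ is loose in the complement of the others, and that $Y\setminus\Gamma$ has infinite Gromov width. Assume also that $T\Gamma\to TY$ has a compactly supported homotopy through monomorphisms to a Lagrangian one. Then $\Gamma$ has a compactly supported isotopy to an exact Lagrangian submanifold.

\item[(DSN)] \cite{DS}, in the form given in \cite{Ne2}. Let $\varphi$ be strictly plurisubharmonic on an open subset of $\C^n$, and suppose that $dd^c\varphi$ extends to a K\"ahler form on $\C^n$. If $\{\varphi\le0\}$ is compact, it is rationally convex.
\end{itemize}

We write $d^c\varphi=-d\varphi\circ J$ and abbreviate plurisubharmonic to psh. \emph{Flat} means vanishing to infinite order. We also use the following standard fact \cite[\S1.3]{St}.
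\begin{itemize}
\item[(P)] If $P$ is compact and polynomially convex, and $\varphi$ is continuous and psh near $P$, then $P\cap\{\varphi\le0\}$ is polynomially convex.
\end{itemize}

\section{Monomial embeddings}

A \emph{divisor} on $M$ consists of a self-transverse immersion $\gamma:\Sigma\to M$ of a closed $(n-2)$-manifold, an orientation of its normal bundle $\nu$, and a locally constant \emph{weight} $m:\Sigma\to\{2,3,\dots\}$. Put $S=\gamma(\Sigma)$. The points with exactly $k$ preimages form a submanifold $S_k$ of codimension $2k$, and $S_{\ge k}=\bigcup_{l\ge k}S_l$ is a compact polyhedron.

\begin{lemma}\label{charts}
There are a metric on $\nu$, making it a Hermitian line bundle, and an immersed tubular neighbourhood $\tau$ of $\gamma$, defined near the zero section of $\nu$, with the following property. Each point of $S_k$ is the centre of a chart $(x,z)\in\R^{n-2k}\times\C^k$ in which the sheets of $\gamma$ are the sets $\{z_j=0\}$. Along the $j$th sheet, $z_j$ is a unitary fibre coordinate for $\tau$, and the other coordinates are constant on the fibres.
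\end{lemma}

\begin{proof}
We use descending induction on $k$. Suppose that the metric and $\tau$ are given near $S_{\ge k+1}$. The normal bundle of $S_k$ is locally the sum $\nu_1\oplus\dots\oplus\nu_k$ of the normal bundles of the sheets. Near $S_{\ge k+1}$, the sum of their $k$ radial vector fields is tangent to these sheets. It is also Euler-like along $S_k$: it vanishes there and its normal linearization is the identity. Both conditions are convex. So a partition of unity extends this field along all of $S_k$, and extends the metric over $\gamma^{-1}(S_k)$, without changing them near $S_{\ge k+1}$.

An Euler-like field is the radial field of a unique germ of tubular neighbourhood \cite[\S2]{BLM}. In this neighbourhood the sheets are smooth and invariant under dilations, so they are the coordinate hyperplanes. Unitary coordinates on the $\nu_j$ now give the charts, and these define the metric and $\tau$ near $S_k$. By uniqueness, they agree with the old ones near $S_{\ge k+1}$.
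\end{proof}

We fix such a structure and use only these charts at points of $S$. Two of them with the same centre differ by $(x,z)\mapsto(x'(x),(e^{i\vartheta_j(x)}z_j)_j)$ and a permutation of the sheets. Let $m_j$ be the weight of the $j$th sheet. A smooth complex function $u$ on an open subset of $M$ is \emph{adapted} if
\[
\p_{z_j}^a\p_{\bar z_j}^bu=0\quad\text{on }\{z_j=0\}\qquad\text{whenever }m_j\nmid b .
\]
This condition is independent of the chart, vacuous off $S$, and closed in the $C^\infty$ topology. A holomorphic function of adapted functions is adapted, so adapted maps to $X$ are well defined. If $\chi$ is a cutoff function equal to $1$ near $0$, then $\chi(|x|)\prod_j\chi(|z_j|)$ is adapted. Hence there are real adapted bump functions with arbitrarily small supports. By summing them, we see that every closed set is the zero set of a real adapted function.

Put
\[
\mu(x,z)=(x,z,\bar z_1^{m_1},\dots,\bar z_k^{m_k})\in\C^{n-2k}_\zeta\times\C^k_z\times\C^k_w,
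\]
and let $Q$ be the image of $\mu$. The holomorphic map
\begin{equation}\label{F}
F(\zeta,z,w)=\Bigl(\zeta,\ \bigl(\tfrac12(z_j^{m_j}+w_j)\bigr)_j,\ \bigl(\tfrac1{2i}(z_j^{m_j}-w_j)\bigr)_j\Bigr)
\end{equation}
satisfies $F\circ\mu=(x,\Re z_j^{m_j},\Im z_j^{m_j})$. Moreover, $\Im F$ is a submersion with zero set $Q$.

\begin{lemma}\label{ext}
Locally, an adapted function has the form $\tilde u\circ\mu$, where $\tilde u$ is smooth and $\bar\p\tilde u$ is flat along $Q$.
\end{lemma}

\begin{proof}
Consider one variable $z=z_j$ of weight $m$, treating the others as parameters. For $z\neq0$,
\[
u(z)=\sum_{a=0}^{m-1}z^au_a(z^m),\qquad u_a(z^m)=\frac1m\sum_{\omega^m=1}(\omega z)^{-a}u(\omega z).
\]
The $u_a$ extend smoothly across $0$. Indeed, the Taylor series of $u$ involves only $z$ and $\bar z^m$. By Borel's lemma we can therefore subtract a sum of the displayed form with smooth coefficients and assume that $u$ is flat. Then the $u_a$ are flat too. The formula shows that the $u_a$ remain adapted in the other variables.

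Iteration gives a finite sum $u=\sum_a z^a\,(u_a\circ F\circ\mu)$ over multi-indices, with $u_a$ smooth on $\R^n$. Extend $u_a$ to $\tilde u_a$ on $\C^n$ with $\bar\p\tilde u_a$ flat along $\R^n$, and take $\tilde u=\sum_a z^a\,(\tilde u_a\circ F)$.
\end{proof}

Thus the differentials of adapted functions generate a locally free $C^\infty$-module, with basis $dx_l,dz_j,d(\bar z_j^{m_j})$. Let $E$ be the dual complex vector bundle, of rank $n$, with dual frame $\p_{x_l},\p_{z_j},\p_{w_j}$. The natural map $\iota:\TC M\to E$ is
\[
\iota\p_{x_l}=\p_{x_l},\qquad \iota\p_{z_j}=\p_{z_j},\qquad \iota\p_{\bar z_j}=m_j\bar z_j^{m_j-1}\p_{w_j}.
\]
It is invertible off $S$ and injective on $TM$ everywhere. For an adapted map $f$, the complex-linear extension of $df$ factors uniquely as $d_\C f=A_f\iota$, with $A_f:E\to f^*TX$. We call $f$ \emph{monomial} if it is adapted and $A_f$ is an isomorphism. Off $S$, this just means that $f$ is a totally real immersion.

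By Lemma~\ref{ext}, a monomial map is locally
\begin{equation}\label{model}
f=\Phi\circ\mu,\qquad \Phi\text{ a local diffeomorphism with $\bar\p\Phi$ flat along }Q.
\end{equation}
The Taylor series of $\Phi$ at $0$ is holomorphic. So the complex tangent space has dimension $k$ along $S_k$. A point of $S_1$ is hyperbolic if its weight is $2$, and has $b=c=0$ otherwise. There are no elliptic points.

\section{Convexity of monomial embeddings}

Let $f:V\to X$ be a monomial embedding of an open set $V\subset M$. Identify $V$ with its image, and let $\delta$ be the distance to $V$. By Lemma~\ref{ext} and \eqref{model}, each adapted function $u$ has local extensions $\tilde u$ to $X$ with $\bar\p\tilde u=O(\delta^\infty)$. Their jets are determined by $u$ on the totally real set $V\setminus S$, hence on $V$ by continuity. A partition of unity therefore gives a global extension $\tilde u$, unique up to flat terms.

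\begin{lemma}\label{rho}
Near any compact set $K\subset V$ there is a smooth psh function $\rho\asymp\delta^2$ that is strictly psh off $S$. For real adapted functions $\theta_1,\dots,\theta_s$, the function
\[
\rho_\theta=\rho+\sum_l(\Re\tilde\theta_l)^2
\]
is psh near each point of $V$ in the domain of $\rho$, strictly so off $S$. The form $d^c\rho_\theta$ vanishes on $TV$.
\end{lemma}

\begin{proof}
Choose finitely many adapted functions $u_l$ whose differentials span $E^*$ along $K$. Then $\psi=\sum|\tilde u_l|^2+\mathrm{const}$ is strictly psh near $K$. Next choose a finite tuple $g$ of real adapted functions which, near each point of $K$, includes the components of $F\circ\mu$ for some chart. Then $\rho_0=|\Im\tilde g|^2\asymp\delta^2$, and $\p\tilde g$ is injective along $V\setminus S$. Write $\mathcal L$ for the Levi form. For unit vectors $v$,
\[
\mathcal L_{\rho_0}(v)=\tfrac12|\p\tilde g(v)|^2+O(\delta^\infty),\qquad
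|\p\rho_0(v)|\le\sqrt{\rho_0}\,|\p\tilde g(v)|+O(\delta^\infty).
\]
Put $\rho=(1+\eps\psi)\rho_0$. With constants $c,C>0$ independent of small $\eps>0$,
\begin{align*}
\mathcal L_\rho(v)&\ge\tfrac14|\p\tilde g(v)|^2-C\eps\sqrt{\rho_0}\,|\p\tilde g(v)|+c\eps\rho_0-O(\delta^\infty)\\
&\ge\tfrac18|\p\tilde g(v)|^2+(c\eps-2C^2\eps^2)\rho_0-O(\delta^\infty).
\end{align*}
Fix $\eps<c/(2C^2)$ and shrink the neighbourhood. This gives $\rho$. Adding $(\Re\tilde\theta_l)^2$ changes the Levi form by a nonnegative term and a flat term, so the estimate persists. Finally, $d\rho=0$ and $d^c\Re\tilde\theta_l=d\Im\tilde\theta_l$ at points of $V$, and $\Im\tilde\theta_l$ vanishes on $V$.
\end{proof}

\begin{lemma}\label{near}
If $X=\C^n$ and $K\subset V$ is compact and polynomially convex, then so is every compact subset of some neighbourhood of $K$ in $V$.
\end{lemma}

\begin{proof}
Take a polynomially convex compact neighbourhood $P$ of $K$ inside the domain of $\rho$. By (P), $P\cap V$ is polynomially convex. Any compact subset of $P\cap V$ is the zero set of a real adapted function $\theta$. Apply (P) to $P\cap V$ and $\rho_\theta$.
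\end{proof}

\begin{proposition}\label{stein}
A monomial embedding of $M$ satisfies \textup{(1)--(3)}. Put $\Omega_t=\{\rho<t^2\}$. For each adapted function $u$ on $M$ there are $u_t\in\mathcal O(\Omega_{2t})$ with
\begin{equation}\label{approx}
\sup_{\overline\Omega_t}|u_t-\tilde u|=O(t^\infty)\qquad(t\to0).
\end{equation}
\end{proposition}

\begin{proof}
Take $K=M$ in Lemma~\ref{rho}. By the Morse--Bott lemma, the sets $\Omega_t$ for small $t$ form a basis of tubular neighbourhoods. They are strongly pseudoconvex and carry the strictly psh function $\psi$, so they are Stein. Applying (P) to small closed coordinate balls gives local polynomial convexity.

For \eqref{approx} we follow H\"ormander and Wermer \cite{HW}. H\"ormander's estimate, with a fixed large multiple of $\psi$ as weight, solves $\bar\p v_t=\bar\p\tilde u$ on $\Omega_{2t}$ with a constant independent of $t$. Hence $\|v_t\|_{L^2}=O(t^\infty)$. Each point of $\overline\Omega_t$ is the centre of a ball in $\Omega_{2t}$ of radius comparable to $t$, so
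\[
\sup_{\overline\Omega_t}|v_t|\le C\bigl(t^{-n}\|v_t\|_{L^2}+t\sup_{\Omega_{2t}}|\bar\p\tilde u|\bigr)=O(t^\infty).
\]
Take $u_t=\tilde u-v_t$. Real adapted functions form a unital algebra that separates points, so (3) follows from the Stone--Weierstrass theorem.
\end{proof}

\section{An $h$-principle}

A \emph{formal solution} for an embedding $f_0:M\to X$ is a divisor together with a complex isomorphism $A:E\to f_0^*TX$ such that $A\iota|_{TM}$ is homotopic to $df_0$ through real monomorphisms.

\begin{proposition}\label{hp}
Given a formal solution, $f_0$ has an arbitrarily $C^0$-small isotopy to an embedding $f$ that is monomial for the given divisor. If $X=\C^n$, we can make $f(S)$ polynomially convex.
\end{proposition}

\begin{proof}
All maps below are $C^0$-close to $f_0$, and we identify their pullbacks of $TX$ by parallel transport. We need maps $\exp_y:(T_yX,0)\to(X,y)$ that are holomorphic, tangent to the identity, and smooth in $y$. They are obtained by inverting
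\[
y'\longmapsto\sum_l\chi_l(y)\,(d\kappa_l)_y^{-1}\bigl(\kappa_l(y')-\kappa_l(y)\bigr),
\]
where the $\kappa_l$ are holomorphic charts and $(\chi_l)$ is a partition of unity.

\emph{Step 1: the germ along $S$.} We deform $(f_0,A)$ through pairs $(f,A)$, consisting of a map and an isomorphism $E\to f^*TX$, to achieve the following for decreasing $k\ge1$:
\begin{quote}
Near $S_{\ge k}$, $f$ is a monomial embedding and $A=A_f$. The set $f(S_{\ge k})$ misses $f_0(M)$, and is polynomially convex if $X=\C^n$.
\end{quote}
Assume this for $k+1$. The restriction of $A$ to $\TC S_k\subset E|_{S_k}$ is injective, and near $S_{\ge k+1}$ it equals $d_\C(f|_{S_k})$. By (G), a homotopy with compact support in $S_k$ deforms it to the differential of a totally real immersion $g:S_k\to X$. Since $\dim S\le n-2$, a small compactly supported perturbation ensures that $g$ and $f|_{S_{\ge k+1}}$ together give an injection of $S_{\ge k}$ that misses $f_0(M)$.

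Suppose $X=\C^n$. By Lemma~\ref{near}, there is a small compact neighbourhood $V'$ of $S_{\ge k+1}$ in $S_{\ge k}$, on which nothing has moved, with $f(V')$ polynomially convex. Choose a compact domain $P\subset S_k$ containing $S_k\setminus V'$, with boundary in the interior of $V'$. Apply (AW) to $f(V')$ and $g|_P$. The image of $S_{\ge k}$ becomes polynomially convex, and the preceding properties persist. (If $\dim S_k=0$, no perturbation is needed.)

By homotopy lifting, we deform $A|_{S_k}$ along with these changes, so that $A=d_\C g$ on $\TC S_k$. Choose a cutoff $\chi$ on $S_k$ which equals $1$ outside a compact set and is supported where $(g,A)=(f,A_f)$ and $f$ is monomial. Near $S_k$, put
\[
f'(x,z)=\exp_{g(x)}\Bigl(\chi(x)\exp_{g(x)}^{-1}f(x,z)+(1-\chi(x))\,A_x\sum_j\bigl(z_j\p_{z_j}+\bar z_j^{m_j}\p_{w_j}\bigr)\Bigr).
\]
This formula is independent of the chart. The map $f'$ is adapted, since the maps $\exp_y$ are holomorphic. It agrees with $f$ near $S_{\ge k+1}$, and $A_{f'}=A$ along $S_k$. We thus have a monomial germ along $S_{\ge k}$. It is an immersion and is injective on $S_{\ge k}$, so it is an embedding near that set. The homotopy extension property extends our deformation over $S_{\ge k}$ to $M$, ending at $(f',A_{f'})$ near $S_{\ge k}$. This completes the induction. Call the resulting homotopy of maps $f_t$, $0\le t\le1$.

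\emph{Step 2: realizing the germ by a small isotopy.} Let $U$ be a thin regular neighbourhood of $S$, and let $I=[0,1]$. Over $U$, both $f_0$ and $f_1$ have nowhere vanishing normal fields. These give monomorphisms $T(U\times I)\to TX$ over $U\times\p I$. They extend over $U\times I$, because the Stiefel manifold $V_{2n,n+1}$ is $(n-2)$-connected and $\dim(S\times I)\le n-1$. The Smale--Hirsch theorem gives an immersion $G:U\times I\to X$, $C^0$-close to $(p,t)\mapsto f_t(p)$, with ends $f_0$ and $f_1$.

By general position, we may assume that $G$ is injective on $S\times I$ and that $G(S\times(0,1])$ misses $f_0(M)$. After shrinking $U$, $G$ is an embedding that meets $f_0(M)$ only at $t=0$. Let $\chi$ be a cutoff supported in $U$ and equal to $1$ near $S$. Then $p\mapsto G(p,t\chi(p))$, extended by $f_0$, is a small isotopy of embeddings. Its endpoint $f_2$ equals $f_1$ near $S$. We now have an isomorphism $A:E\to f_2^*TX$, equal to $A_{f_2}$ near $S$, such that $A\iota|_{TM}$ is homotopic to $df_2$.

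\emph{Step 3: the complement of $S$.} The last homotopy restricts to a loop of monomorphisms over a regular neighbourhood of $S$. This loop is contractible, because $V_{2n,n}$ is $(n-1)$-connected and $\dim S+1\le n-1$. So we may assume that the homotopy is constant on a neighbourhood $U_1$ of $S$. Apply (G) outside a smaller open neighbourhood $U_0$ with smooth boundary, keeping a collar fixed. If the isotopy is small enough, its moving part misses $f_2(\overline U_0)$. The resulting embedding of $M$ equals $f_2$ near $S$ and is totally real off $S$, so it is monomial.
\end{proof}

\section{Formal solutions and the proof of Theorem \ref{A}}

\begin{proposition}\label{K}
Every $\alpha\in\widetilde K(M)$ equals $[E]-[\TC M]$ for a divisor with weights at most $N=\lfloor n/2\rfloor+1$. For an embedded divisor of weight $2$,
\begin{equation}\label{emb}
[E]-[\TC M]=L_\Sigma^2-L_\Sigma,
\end{equation}
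where $L_\Sigma$ is the line bundle whose Chern class is dual to $\Sigma$ cooriented by $\bar\nu$.
\end{proposition}

\begin{proof}
Write $H=\mathcal O(1)$. By (S) and cellular approximation, $\alpha=u^*(H-1)$ for a stable map $u:M_+\to\CP^{N-1}$. Since $(1-H)^N=0$ on $\CP^{N-1}$,
\[
H-1=\sum_{m=2}^N(-1)^m\binom Nm(H^m-H).
\]
Stable maps form a group, so $\alpha=\sum_mu_m^*(H^m-H)$ with $u_m=(-1)^m\binom Nmu$.

The space $\CP^{N-1}$ is the Thom space of $H\to\CP^{N-2}$. By the Pontryagin--Thom construction, $u_m$ is represented by a closed submanifold $\Sigma_m\subset M\times\C^r$, for large $r$, whose normal bundle is pulled back from $H\oplus\C^r$. As $\dim\Sigma_m=n-2<n$, the multi-compression theorem \cite{RS} makes the summand $\C^r$ vertical by an isotopy. The projection of $\Sigma_m$ to $M$ is then an immersion.

Translate the $\Sigma_m$ apart and perturb them. Their union is an embedding $(\gamma,\epsilon):\Sigma\to M\times\C^r$ with $\gamma$ self-transverse. Give $\Sigma_m$ weight $m$, and orient $\nu$ so that $\bar\nu$ is the pullback of $H$. For $v\in\nu$, write $\epsilon(v)$ for the value of $\epsilon$ at its base point. Then $u_m$ is the collapse map of the tubular neighbourhood
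\begin{equation}\label{tube}
(v,y')\longmapsto(\tau(v),\epsilon(v)+y')
\end{equation}
of $\Sigma_m$.

We compute the class of the two-term complex $\mathcal C=(\iota:\TC M\to E)$. For $v$ in a small closed disc bundle of $\nu$, let $\ell_v\subset\TC M$ and $\ell'_v\subset E$ be the lines at $\tau(v)$ spanned by the vectors $\p_{\bar z}$ and $\p_w$ of the corresponding sheet. The bundles $\ell$ and $\ell'$ are pullbacks of $\bar\nu$ and $\bar\nu^m$. Up to the factor $m$, the map $\iota:\ell\to\ell'$ is multiplication by the $(m-1)$st power of the tautological section. So this complex is the pullback of the one representing $H^m-H$ on the Thom space.

The lines $\ell_v$ at a given point of $M$ are distinct coordinate lines. By a partition of unity, choose a Hermitian metric on $\TC M$ for which they are orthogonal. Let $P_v$ be the orthogonal projection onto $\ell_v$. In a chart, $P_v=(d\bar z_j+\beta)\otimes\p_{\bar z_j}$, where $\beta$ is a combination of the forms $dx$ and $dz$. Let $P_v$ act on $E$ by $(dw_j+m_j\bar z_j^{m_j-1}\beta)\otimes\p_{w_j}$. The $P_v$ are then mutually annihilating projections of $\mathcal C$ onto the subcomplexes $\ell_v\to\ell_v'$. For a cutoff $\chi$ with small support and equal to $1$ near $0$,
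\[
T(p)=\sum_{\tau(v)=p}\chi(|v|)\,\epsilon(v)P_v
\]
is a smooth $r$-tuple of commuting endomorphisms of $\mathcal C$.

Let $\mathcal K_t$, $0\le t\le 1$, be the total Koszul complex of the tuple $y-tT(p)$ acting on $\mathcal C$, over $(p,y)\in M\times\C^r$. It is exact for large $|y|$, so its class in compactly supported $K$-theory is independent of $t$. The class of $\mathcal K_0$ is $[E]-[\TC M]$ times the Bott class.

The complex $\mathcal K_1$ is exact unless $y$ is a joint eigenvalue of $T(p)$ on the homology of $\mathcal C_p$. This happens precisely on $(\gamma,\epsilon)(\Sigma)$. In the neighbourhood \eqref{tube} of that set, $P_v$ splits $\mathcal K_1$ into two summands. One is exact. The other is the product of $\ell\to\ell'$ with the Koszul complex of $y'$. So the class of $\mathcal K_1$ is $\sum_mu_m^*(H^m-H)$ times the Bott class. Bott periodicity gives $[E]-[\TC M]=\alpha$. The same computation with $r=0$ gives \eqref{emb}.
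\end{proof}

One obstruction remains. Let $\mathsf V\simeq V_{2n,n}$ be the space of real monomorphisms $\R^n\to\C^n$. It is $(n-1)$-connected. The group $\pi_n(\mathsf V)$ is cyclic, generated by a small sphere linking the set of real-linear maps of rank $n-1$.

Let $A:E\to f_0^*TX$ be any isomorphism, and let $B\cong\R^n$ be a coordinate ball in $M\setminus S$. The complement of a ball in $M$ has the homotopy type of an $(n-1)$-complex, and $A\iota$ is invertible over $B$. Hence $df_0$ is homotopic to $A\iota\circ s$, where $s:TM\to\TC M$ is a real monomorphism equal to the inclusion outside a compact subset of $B$. It defines a class
\begin{equation}\label{obs}
[s]\in\pi_n(\mathsf V).
\end{equation}

\begin{lemma}\label{top}
Adding a suitable nonempty embedded divisor of weight $2$ in $B$ produces a formal solution for $f_0$.
\end{lemma}

\begin{proof}
Use coordinates $(y,t)\in\R^{n-1}\times\R$ on $B$. Let $D=\{r\le0\}\subset\R^{n-1}$ be a nonempty compact smooth domain. We take $r$ to be the signed distance near $\p D$, and negative and Morse in the interior. Add the divisor $\Sigma'=\p D\times\{0\}$, with weight $2$ and normal coordinate $z=r+it$. Denote the new bundle map by $\iota':\TC M\to E'$.

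Let $\eta:B\to[0,1]$ have compact support and equal $1$ near $D\times\{0\}$. Put
\[
h=1-\eta+\eta\,(r-it),\qquad \xi=(\nabla r,i)\in\C^n,\qquad b_\sigma=\mathrm{id}+\sigma(h-1)\Pi\quad(0\le\sigma\le1),
\]
where $\Pi$ is the Hermitian projection onto $\C\xi$. Then $h^{-1}(0)=\Sigma'$ and $h^{-1}((-\infty,0])=D\times\{0\}$. Near $\Sigma'$ we have $h=\bar z$ and $\xi=2\p_{\bar z}$. There $b_1$ fixes $\p_x$ and $\p_z$, and multiplies $\p_{\bar z}$ by $\bar z$. Off $\Sigma'$ it is invertible. Therefore $A\iota b_1=A'\iota'$ for an isomorphism $A':E'\to f_0^*TX$. It remains to choose $D$ so that $[b_1|_{\R^n}]=[s]$.

Put $h_\sigma=1+\sigma(h-1)$. The map $b_\sigma|_{\R^n}$ fails to be injective exactly when $h_\sigma=0$ and $\C\xi$ contains a nonzero real vector. This means that $t=0$, $y\in D$, $\nabla r(y)=0$ and $\sigma=1/(1-r(y))$. At each such point $b_\sigma=\operatorname{diag}(1,\dots,1,0)$. Its real kernel is $\R e_n$, and its real cokernel is $i\R^{n-1}\oplus\C$. Since $\Pi e_n=(-i\nabla r,1)/(1+|\nabla r|^2)$, to first order at that point
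\[
b_\sigma e_n=\bigl(i\nabla r,\ 1+\sigma(r-1)-i\sigma t\bigr).
\]
So the homotopy crosses the maps of rank $n-1$ transversally. The sign of the crossing is a fixed sign times that of $\det\operatorname{Hess}r(y)$. Hence $[b_1|_{\R^n}]$ is $\chi(D)$ times a fixed generator. As $n-1\ge2$, every integer is the Euler characteristic of some nonempty $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Proposition~\ref{K} to $[f_0^*TX]-[\TC M]$. Complex bundles of rank $n$ on $M$ are determined by their $K$-classes, so $E\cong f_0^*TX$. Lemma~\ref{top} gives a formal solution. Now apply Propositions \ref{hp} and \ref{stein}.
\end{proof}

\section{Rational convexity}

\begin{proposition}\label{rat}
Let $f:M\to\C^n$ be a monomial embedding with $f(S)$ polynomially convex. Suppose that some connected component $\Sigma_0$ of $S$ lies in $S_1$ and has weight $2$. Then $f$ is isotopic, relative to a neighbourhood of $S$, to a monomial embedding with rationally convex image.
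\end{proposition}

\begin{proof}
Identify $M$ with $f(M)$.

\emph{Step 1: a global potential.} Let $K$ be the disjoint union of $\Sigma_0$ and a thin, compact, smooth regular neighbourhood $K'$ of $S\setminus\Sigma_0$. By Lemma~\ref{near}, $K$ is polynomially convex. Fix $p\in\Sigma_0$. Choose real adapted functions $\theta_l$ near $K$ as follows.
\begin{itemize}
\item Near $K'$, use one function which vanishes on $K'$ and equals $e^{-1/s}$ on an exterior collar with parameter $s>0$.
\item Near $\Sigma_0$, use the functions $\chi_a(x)\Re z^2$ and $\chi_a(x)\Im z^2$ of finitely many charts, where $\sum\chi_a^2=1$ and one $\chi_a$ equals $1$ near $p$. Thus $\sum\theta_l^2=|z|^4$ there.
\end{itemize}
In the proof of Lemma~\ref{rho}, arrange that $\psi(p)=0$ and that the only nonzero components of $g$ near $p$ are $x,\Re z^2,\Im z^2$.

The function $\rho_\theta$ has zero set $K$. Take a polynomially convex compact neighbourhood $P$ of $K$ in its domain. There is a smooth psh function $\sigma\ge0$ on $\C^n$ which has zero set $P$ and is strictly psh off $P$ \cite[Theorem 1.3.8]{St}. Form $\chi\rho_\theta+C\sigma$, where $\chi$ is a cutoff equal to $1$ near $P$ and $C$ is large. Modify this function outside a large ball by a regularized maximum. We obtain a smooth psh function $\phi\ge0$ on $\C^n$ such that:
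\begin{itemize}
\item $\phi^{-1}(0)=K$, and $\phi=\rho_\theta$ near $K$;
\item $\phi$ is strictly psh off $S$, and equals $C_1|Z|^2-C_2$ near infinity.
\end{itemize}

Put $\lambda=d^c\phi$ and $W=\{\phi\le\eps^4\}$, where $\eps^4$ is a small regular value. The Liouville field of $\lambda$ is the gradient of $\phi$ for the K\"ahler form $d\lambda$, so it is transverse to $\p W$. By Lemma~\ref{rho}, $\lambda|_{TM}=0$ near $M\cap W$. Hence $M\setminus S$ is Lagrangian and tangent to the Liouville field there, and $\Lambda=M\cap\p W$ is Legendrian.

The set $M\cap W$ is a regular neighbourhood of $S$, and $S$ has codimension two. So $M\setminus W$ is connected, and each component of $M\cap W$ has connected boundary.

\emph{Step 2: looseness.} We show that for small $\eps$, the component of $\Lambda$ around $\Sigma_0$ is loose in the complement of the others. Use the chart $\Phi$ of \eqref{model} at $p$, and rescale by $(\zeta,z,w)\mapsto(\eps^2\zeta,\eps z,\eps^2w)$. This preserves $Q$. The pulled-back complex structures converge in $C^\infty_{\rm loc}$ to the standard one, because $\bar\p\Phi$ is flat at $0$. By \eqref{F} and the choices at $p$, the pullbacks of $\eps^{-4}\phi$ converge in $C^\infty_{\rm loc}$ to
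\[
\phi_\infty=|y|^2+\tfrac12(|z|^4+|w|^2),\qquad \zeta=x+iy .
\]
On $\{\phi_\infty=1,\ z\ne0\}$, introduce
\[
\vartheta=\arg z,\qquad a+ib=\frac{w}{\sqrt2\,|z|^2},\qquad \eta=\frac y{|z|^4},\qquad s=\vartheta+ab\in\R/2\pi\Z .
\]
The coordinates $(s,a,b,x,\eta)$ identify this hypersurface with all of $(S^1\times\R^2)\times T^*\R^{n-2}$, and
\[
\frac{d^c\phi_\infty}{2|z|^4}=d\vartheta+a\,db-b\,da-\eta\,dx=ds-2b\,da-\eta\,dx .
\]
Its intersection with $Q$ is the product of the zero section with the Legendrian knot $\kappa$ given by $a+ib=e^{-2i\vartheta}/\sqrt2$. The front of $\kappa$ is
\[
(a,s)=\bigl(\tfrac1{\sqrt2}\cos2\vartheta,\ \vartheta-\tfrac14\sin4\vartheta\bigr).
\]
Since $s$ is strictly increasing, the front is embedded in the cylinder. It consists of four graphs over the same interval, stacked cyclically and joined alternately by left and right cusps. Shorten one of the four arcs by moving its two cusps towards each other. This is an isotopy of embedded fronts, and it produces a zigzag. Thus some contact box in $S^1\times\R^2$ meets $\kappa$ in a standard zigzag arc.

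A loose chart is, by definition \cite{Mu}, the product of such a box with a sufficiently large polydisc in $T^*\R^{n-2}$, containing the product of the arc and the zero section. A contact embedding of the box lifts to the product with $T^*\R^{n-2}$, by multiplying $\eta$ by the conformal factor. All of $T^*\R^{n-2}$ is available, so the limit Legendrian has a relatively compact loose chart. By Gray's stability theorem for pairs, this chart persists under $C^\infty$-small changes of the contact structure and the Legendrian. So $\Lambda$ has a loose chart near $p$ for small $\eps$. Fix such an $\eps$.

\emph{Step 3: an exact Lagrangian cap.} Attach the negative symplectization of $\p W$ to $\C^n\setminus\operatorname{int}W$, obtaining $Y$. Attach the cylinder over $\Lambda$ to $M\setminus\operatorname{int}W$, obtaining $\Gamma\subset Y$. The symplectic form is standard near infinity in $\C^n$, so $Y\setminus\Gamma$ has infinite Gromov width.

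On $M\setminus\operatorname{int}W$ the map $d_\C f$ is invertible. Use the K\"ahler metric of $d\lambda$ and the metric it induces on $M$. Polar decomposition deforms $d_\C f$ to a unitary map, and this homotopy is constant where $M$ is Lagrangian. So (EM) applies, and gives a compactly supported isotopy $\Gamma_s$ from $\Gamma_0=\Gamma$ to an exact Lagrangian $\Gamma_1$.

The Liouville flow $\varphi^t$ of $Y$ is complete. For large $T$, the submanifolds $\varphi^t(\Gamma_0)$, $0\le t\le T$, and $\varphi^T(\Gamma_s)$, $0\le s\le1$, all coincide with $\Gamma$ near the attached end. Gluing back $M\cap W$ gives an isotopy of $M$ in $\C^n$, which we parametrize so that it is fixed near $M\cap W$.

The endpoint $M'$ is Lagrangian, hence totally real, off $S$. So it is monomial. A primitive of $\lambda$ on $M'\setminus W$ is constant near each component of $\Lambda$. Each component of $M\cap W$ has connected boundary, so the primitive extends by constants. Thus $\lambda|_{TM'}=dh$ for a smooth real function $h$ on $M'$ that is locally constant near $S$.

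\emph{Step 4: rational convexity.} Let $\rho'$ and $\Omega_t=\{\rho'<t^2\}$ be given by Proposition~\ref{stein} for $M'$. The function $u=\phi|_{M'}+ih$ is adapted, because near $S$ it is $\sum\theta_l^2$ plus a locally constant imaginary term. We claim that near $M'$
\begin{equation}\label{lower}
\phi-\Re\tilde u\ge c\rho'\qquad\text{for some }c>0 .
\end{equation}
Near $S$, the left side is $\rho+\sum(\Im\tilde\theta_l)^2$ up to a flat term, so the claim holds there. At a point of $M'\setminus S$, the left side vanishes, and both its $d$ and its $d^c$ vanish on $TM'$. As $TM'\oplus iTM'=\C^n$, its differential is zero. Its real Hessian therefore has $TM'$ in its kernel. Its Levi form is that of $\phi$, so the Hessian is positive on $iTM'$. Compactness gives \eqref{lower}.

Take $u_t$ as in \eqref{approx}, and consider on $\Omega_t$ the function
\[
\varphi_t=\phi+t^3|Z|^2-\Re u_t-\tfrac12ct^2 .
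\]
For small $t$, it is negative on $M'$ and positive near $\p\Omega_t$. Moreover, $dd^c\varphi_t$ extends to the K\"ahler form $dd^c(\phi+t^3|Z|^2)$ on $\C^n$. By (DSN), the compact sets $\{\varphi_t\le0\}$ are rationally convex. Their intersection is $M'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} and Corollary \ref{poly}]
The proof of Theorem~\ref{A} gives a monomial embedding with $f(S)$ polynomially convex. Lemma~\ref{top} supplies a component $\Sigma_0$ as in Proposition~\ref{rat}. So we may assume that $M\subset\C^n$ is monomial and rationally convex.

Let $\Omega$ be a neighbourhood of $M$ on which $\rho$ is psh, and let $\mathbb B\supset M$ be a closed ball. By rational convexity and compactness, there are polynomials $q_1,\dots,q_s$ with $|q_l|>1$ on $M$ such that the sets $\{|q_l|<1\}$ cover $\mathbb B\setminus\Omega$. Put $q=\prod q_l$, and let $G\subset\C^{n+1}$ be the graph of $1/q$ over $M$.

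The polynomial hull $\widehat G$ lies in $\{Z_{n+1}q=1\}$. On that hypersurface each $1/q_l$ is a polynomial, so $|q_l|\ge1$ on $\widehat G$. Hence $\widehat G$ projects into $\Omega$. By (P), $G=\widehat G\cap\{\rho\le0\}$ is polynomially convex. Property (3) and the Oka--Weil theorem show that polynomials are dense in $C(G)$. This proves both statements.
\end{proof}

\section{Proof of Theorem \ref{C}}

\begin{lemma}\label{nec}
The CR-singular locus $\Sigma$ of a hyperbolic embedding $f$ is a submanifold of codimension two. With weight $2$ and a suitable coorientation, it is the divisor of a formal solution for $f$.
\end{lemma}

\begin{proof}
In the coordinates of the introduction, the differential of $\det d_\C f$ along the complex tangent line is a nonzero multiple of $z\mapsto bz+2c\bar z$. This map is invertible. So $\Sigma$ is a submanifold of codimension two, transverse to the complex tangent lines. Take these lines as $\nu$, and choose a tubular neighbourhood tangent to them.

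Near $\Sigma$, choose splittings $\TC M=T'\oplus\C\p_{\bar z}$ and $f^*TX=d_\C f(T')\oplus\ell''$. The vector $d_\C f(\p_{\bar z})$ vanishes on $\Sigma$. Its $\ell''$-component is $b(x)z+2c(x)\bar z+O(|z|^2)$, with $|b|<2|c|$. Using a cutoff with small support, deform this vector linearly to $2c(x)\bar z\in\ell''$ near $\Sigma$, leaving the map on $T'$ unchanged. During the deformation, the bundle map is fixed on $\Sigma$ and invertible off $\Sigma$. So it stays injective on $TM$. The final map is $A\iota$ for an isomorphism $A$ with $A\p_w=c$.
\end{proof}

The next lemma is a formal version of Webster's index formula \cite{We}.

\begin{lemma}\label{euler}
For an embedded divisor of weight $2$, the bundle $E/\iota(TM)$ has Euler number $\chi(M)+\chi(\Sigma)$.
\end{lemma}

\begin{proof}
Off $\Sigma$, the map $v\mapsto[i\,\iota v]$ is an isomorphism $TM\to E/\iota(TM)$. By our convention it preserves local orientations. Near a point of $\Sigma$, trivialize the quotient by $(\dot\zeta,\dot z,\dot w)\mapsto(\Im\dot\zeta,\dot w-2\bar z\overline{\dot z})$. The map becomes $(\dot x,\dot z)\mapsto(\dot x,4i\bar z\overline{\dot z})$, so this trivialization is negatively oriented.

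Choose a vector field $v$ on $M$ that has nondegenerate zeros and is tangent to $\Sigma$. Arrange that it has the form $(v_\Sigma(x),z)$ near each zero on $\Sigma$. The section $[i\,\iota v]$ has the same zeros as $v$. Off $\Sigma$ the indices agree. Near a zero on $\Sigma$, the section is $(v_\Sigma(x),4i\bar z^2)$. Its index is twice that of $v_\Sigma$, whereas $v$ has the index of $v_\Sigma$. Summing the indices proves the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $f_0$ is isotopic to a hyperbolic embedding with locus $\Sigma$. Lemma~\ref{nec} and \eqref{emb} give $\alpha=L_\Sigma^2-L_\Sigma$. Taking determinants gives $L_\Sigma\cong L$. Lemma~\ref{euler} gives $e(f_0)=\chi(M)+\chi(\Sigma)$. This proves necessity in (a) and (b).

Conversely, suppose that $\alpha=L^2-L$. Let $\Sigma$ be a cooriented submanifold dual to $c_1(L)$, for instance the zero set of a generic section of $L$. Give it weight $2$, and give $\nu$ the opposite orientation. By \eqref{emb}, there is an isomorphism $A:E\to f_0^*TX$. Lemma~\ref{top} yields a formal solution whose divisor is nonempty, embedded and of weight $2$. Proposition~\ref{hp} proves (a).

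For even $n$, we have $\pi_n(\mathsf V)\cong\Z$, and the complementary bundle of a generator is $TS^n$. So the normal Euler numbers of $df_0$ and $A\iota|_{TM}$ differ by $\pm2[s]$, with $[s]$ as in \eqref{obs}. Under the hypotheses of (b), they are equal by Lemma~\ref{euler}. Hence $[s]=0$, and $(\Sigma,A)$ is already a formal solution. Proposition~\ref{hp} proves (b).

Part (c) follows from Propositions \ref{stein}, \ref{hp} and \ref{rat}.
\end{proof}

\end{document}
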